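\documentclass[a4paper,11pt]{article}
\usepackage{amsmath,amssymb,amsthm,parskip}
\usepackage[margin=2.2cm]{geometry}
\newcommand{\Z}{\mathbb Z}\newcommand{\R}{\mathbb R}
\renewcommand{\P}{\mathbb P}\newcommand{\E}{\mathbb E}
\renewcommand{\S}{\mathbb S}\newcommand{\G}{\mathbb G}
\newcommand{\Q}{\mathsf Q}\newcommand{\one}{\mathbf 1}
\DeclareMathOperator{\tr}{tr}\DeclareMathOperator{\dv}{div}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{defn}[thm]{Definition}

\title{A Kosterlitz--Thouless phase\\ for dimers, monomer double-dimers,\\ and spatial random permutations on slabs}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
We consider the nearest-neighbour monomer double-dimer model, or equivalently spatial random permutations, on the two-dimensional slab $\Z^2\times(\Z/K\Z)^{d-2}$, with $K$ even and $d$ large. We prove that it has a phase transition at positive monomer activity. At large activity, the two-point function and the probability that two vertices lie on one loop decay exponentially. On an interval of activities containing zero, both are bounded from below by a power of the distance, whose exponent tends to zero as $d$ grows. The same bound holds for monomer correlations of the uniform dimer model. For these graphs this settles a problem posed by Taggi and Wu. The proof represents the model as an integer flow in a random environment. It then applies a new multiscale theorem for such flows, which needs no Gaussian structure, symmetry or correlation inequality.
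\end{abstract}

\section{Introduction}

This paper concerns the \emph{dimer model}, the \emph{monomer double-dimer model} and \emph{spatial random permutations} on graphs that are two-dimensional but not planar. Taggi and Wu \cite{TW} proved a Mermin--Wagner theorem for these models on slabs of $\Z^3$. Their first open problem is the \emph{Kosterlitz--Thouless transition}: show that, on two-dimensional graphs, correlations decay no faster than polynomially at small positive monomer activity. We prove this for slabs of $\Z^d$ with two infinite directions, when $d$ is large. Slabs of $\Z^3$ are not covered.

\subsection{Main results}

\paragraph{The dimer model.}
On $\Z^2$, monomer correlations decay as $|x|^{-1/2}$ \cite{Dub}, and in three or more infinite directions they exhibit long-range order \cite{T}. The planar theory rests on Kasteleyn's theorem, as does its perturbative extension to weakly non-planar graphs \cite{GRT}. Theorem~\ref{thm:dimer} gives a power-law lower bound for uniform dimers on slabs, which are not perturbations of a solvable model.

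\paragraph{The monomer double-dimer model.}
Exponential decay at large monomer activity is known \cite{BT,KTW}. The lower bounds of \cite{T,QT,KTW} come from infrared estimates and need a transient random walk, so they do not apply to slabs. Theorem~\ref{thm:mdd} establishes slow decay at positive activity, for both the two-point function and the loop connection probability.

\paragraph{Spatial random permutations.}
On bipartite graphs the monomer double-dimer model is the same as the model of nearest-neighbour permutations with weighted fixed points. Betz \cite{Betz} conjectured a Kosterlitz--Thouless transition for a closely related model of lattice permutations. Our theorem produces the conjectured long cycles for nearest-neighbour jumps on slabs.

\subsection{Discussion}

\paragraph{Earlier approaches.}
The Kosterlitz--Thouless phase of the XY model was established by Fr\"ohlich and Spencer \cite{FS}. Their argument uses complex translations of a dual height function with analytic weights; see \cite{GS} for a version with arbitrary shifts. The proofs in \cite{AHPS,vEL} use Lammers' delocalisation theorem \cite{Lam} and correlation inequalities, and \cite{DvEG} treats disordered heights. For dimers on a slab the spin measure of \cite{TW} is complex. The height function has bounded gradients and is not a Markov field. These methods therefore do not apply directly. Numerical evidence for a massless phase in related layered dimer models appears in \cite{CS,DPD}.

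\paragraph{The proof.}
We first show that the number of perfect matchings of a fibre of the slab barely changes when one of the dimers leaving it is moved to a random place. For this we switch along a random alternating path. Switchings counted by a mixing random walk were used for dense expanders in \cite{GJ}. After a suitable conditioning, the model becomes an integer flow on $\Z^2$ whose local weights are nearly constant, except at rare vertices.

We then prove a general theorem on such flows, Theorem~\ref{thm:flow}. Auxiliary variables in the spirit of Edwards and Sokal \cite{ES} turn the integer height into a real height with rare pins. A pin is a factor that is invariant under integer shifts of the height but not under real ones. Averaged over a surrounding annulus, a pin becomes a mixture whose main component is \emph{exactly} invariant under real shifts. Repeating this at all scales removes every pin, and a two-sided shift as in Pfister's argument \cite{Pf} concludes the proof.

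Neutralising charges scale by scale is the idea of \cite{FS}, but here every step is a decomposition of a positive measure. The bookkeeping follows G\'acs' hierarchy of sparse sets \cite{Gacs}. Deformations that are rigid on bad regions also appear in \cite{Ri,MP}.

\subsection{Definitions and main theorems}

Let $K\ge4$ and $L\ge12$ be even, and set
\[
\Lambda=(\Z/L\Z)^2,\qquad H=(\Z/K\Z)^{d-2},\qquad \S=\Lambda\times H,
\]
with nearest-neighbour edges and origin $o$. We call $\{v\}\times H$ the \emph{fibre} over $v$. The norm $|\cdot|$ is the supremum norm. For $M\subset\S$, let $\mathcal D(M)$ be the set of perfect matchings of $\S\setminus M$.

\subsubsection{Dimer model}
The monomer correlation is $\mathcal C(x,y)=|\mathcal D(\{x,y\})|/|\mathcal D(\emptyset)|$.

\begin{thm}\label{thm:dimer}
For every $K$ and $\eta>0$ there is $d_0$ with the following property. For $d\ge d_0$ there is $c>0$ such that, for all $L$ and all odd $t\in[5,L/2]$,
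\[
\mathcal C(o,te_1)\ge c\,t^{-\eta},\qquad \frac1{|\S|}\sum_{x\in\S}\mathcal C(o,x)\ge cL^{-\eta}.
\]
\end{thm}

\subsubsection{Monomer double-dimer model and spatial random permutations}
A configuration consists of a monomer set $M$ and a blue and a red matching in $\mathcal D(M)$. Its probability under $\P_\rho$ is $\rho^{|M|}/Z$. The two matchings form disjoint loops. We write $x\leftrightarrow y$ if $x$ and $y$ lie on one loop, and $|L_o|$ for the number of vertices of the loop through $o$. For $x,y$ at odd distance the two-point function is
\[
\G_\rho(x,y)=\frac1Z\sum_{M\not\ni x,y}\rho^{|M|}\,|\mathcal D(M\cup\{x,y\})|\,|\mathcal D(M)| .
\]
In particular $\G_0=\mathcal C$. In terms of permutations, monomers are fixed points and loops are the other cycles \cite{TW}.

\begin{thm}\label{thm:mdd}
For every $K$, $\eta>0$ and $\rho_0<\infty$ there is $d_0$ with the following property. For $d\ge d_0$ there is $c>0$ such that, for all $L$, all $\rho\in[0,\rho_0]$ and all odd $v\in\Lambda$ with $|v|\ge5$, some odd vertex $x$ in the fibre over $v$ satisfies
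\begin{equation}\label{eq:main}
\G_\rho(o,x)\ge c|v|^{-\eta},\qquad \P_\rho(o\leftrightarrow x)\ge c|v|^{-\eta}.
\end{equation}
Moreover, for all odd $t\in[5,L/2]$,
\begin{equation}\label{eq:cor}
\G_\rho(o,te_1)\ge c\,t^{-\eta},\qquad \frac1{|\S|}\sum_{x\text{ odd}}\G_\rho(o,x)\ge cL^{-\eta},\qquad \E_\rho|L_o|\ge cL^{2-\eta}.
\end{equation}
\end{thm}

Replacing a given path or loop with $j$ vertices by monomers multiplies the weight by $\rho^j$. Hence both quantities in \eqref{eq:main} decay exponentially, uniformly in $L$, when $\rho>2d-1$. The model therefore has a transition between $\rho_0$ and $2d-1$.

\paragraph{Open problems.}
We prove only lower bounds, and we do not identify the exponents. The main case left open is that of thick slabs of $\Z^3$. Section~\ref{sect:flows} does not use that $d$ is large, so what is missing there is an analogue of Proposition~\ref{prop:flat}.

\subsection{Paper organisation and notation}
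Section~\ref{sect:RP} derives local estimates from reflection positivity. Section~\ref{sect:prob} uses them to show that irregular fibres are rare. Section~\ref{sect:rep} constructs the flow representation. Section~\ref{sect:flows} proves the multiscale theorem, and Section~\ref{sect:KT} proves the main theorems.

\paragraph{Notation.}
Let $\Delta=2(d-2)$ be the degree of $H$, and let $N=|H|/2$. In Sections~\ref{sect:RP}--\ref{sect:rep}, $d$ is large and the constants $c,C$ depend only on $K$ and $\rho_0$. A family of events $(B_v)_{v\in\Lambda}$ is \emph{$\epsilon$-rare} if
\[
\P\Big(\bigcap_{v\in I}B_v\Big)\le\epsilon^{|I|}\qquad\text{for all }I\subset\Lambda .
\]
By the pigeonhole principle, the union of $k$ families that are $\epsilon$-rare is $k\epsilon^{1/k}$-rare.

\section{Reflection positivity and its consequences}\label{sect:RP}

The measure $\P_\rho$ is the dimer model on $\mathcal V=\S\times\{\text{blue},\text{red}\}$, with weight $1$ on the edges of each layer and weight $\rho$ on the rungs between the layers. Let $\varepsilon_x=\pm1$ be the parity of $x\in\mathcal V$.

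In each of the $d$ directions, split the edges in two according to the parity of their position in that direction. Together with the rungs, this gives $2d+1$ \emph{classes} $\mathsf c$, with weights $w_{\mathsf c}$. Every vertex meets one edge of each class. Put $W=\sum_{\mathsf c}w_{\mathsf c}$. The reflections through midpoints of edges, including the exchange of the layers, preserve classes, reverse parity and generate a transitive group.

\subsection{Chessboard estimate}

A \emph{label} $\alpha$ consists of an entire function $h$ and affine functions $(\psi_{\mathsf c})$ of one variable. Given labels $(\alpha_x)_{x\in\mathcal V}$, let $\Xi((\alpha_x))$ be the Taylor coefficient of $\prod_x\phi_x$ in
\[
\prod_xh_x(\phi_x)\,\exp\sum_{e=\{x,y\}}\psi_{x,\mathsf c(e)}(\phi_x)\,\psi_{y,\mathsf c(e)}(\phi_y),
\]
where the coefficients of the labels at odd vertices are conjugated. Write $\Xi(\alpha)$ when all labels equal $\alpha$. The label $h=e^{z\phi}$, $\psi_{\mathsf c}=\sqrt{w_{\mathsf c}}\,\phi$ gives the partition function $Z_z(w)$ of matchings of $\mathcal V$ with weight $z$ per uncovered vertex. The next statement is the chessboard estimate \cite{FILS}.

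\begin{prop}\label{prop:chess}
If $\Xi(\alpha_x)>0$ for all $x$, then $|\Xi((\alpha_x))|\le\prod_x\Xi(\alpha_x)^{1/|\mathcal V|}$.
\end{prop}
\begin{proof}
Fix a reflection and expand the exponentials of the crossing edges. This writes $\Xi$ as a scalar product of two vectors, which are given by the same function of the labels on the two halves. By Cauchy--Schwarz, $|\Xi|^2\le\Xi^+\Xi^-$, where $\Xi^\pm$ use the labels of one half and their mirror image.

Among labellings with values in $\{\alpha_x\}$, take one that maximises the ratio of the two sides of the claim. Both of its reflected labellings are again maximisers. Repeated reflections give a constant labelling, for which the ratio is one.
\end{proof}

\begin{lem}\label{lem:crude}
The probability that all edges of a set $S$ are dimers is at most $\prod_{e\in S}(\mathrm e\,w_e/W)$. Also $\G_\rho\le1$.
\end{lem}
\begin{proof}
Deleting a vertex corresponds to the label with $h=\phi$, for which $\Xi=1$. So deleting $j$ vertices multiplies $Z$ by at most $Z^{-j/|\mathcal V|}$. The van der Waerden bound \cite{Eg} states that a doubly stochastic $n\times n$ matrix has permanent at least $n!/n^n$. It gives $Z\ge(W/\mathrm e)^{|\mathcal V|/2}$.
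\end{proof}

\subsection{A sharp exponential bound}

Let $\mathsf c_x$ be the class of the dimer covering $x$.

\begin{lem}\label{lem:sharp}
For $U\subset\mathcal V$ and numbers $a_x(\mathsf c)\in[-1,1]$,
\[
\log\E_\rho\exp\sum_{x\in U}a_x(\mathsf c_x)\le\sum_{x\in U}\Big[d^{-5}+\sum_{\mathsf c}\frac{w_{\mathsf c}}W\Big(a_x(\mathsf c)+Ca_x(\mathsf c)^2+Cd^{-1/4}|a_x(\mathsf c)|\Big)\Big].
\]
\end{lem}
\begin{proof}
Consider any class weights within a factor $\mathrm e^2$ of the original ones. For now, $W$ denotes their sum and $J$ the weighted adjacency matrix. Put $z=d^{-5}$ and $\kappa=d^{-1/4}$. Write $\langle\phi_x\rangle=u$ and $\langle\phi_x\phi_y\rangle$ for the partition functions with these vertices deleted, divided by $Z_z$, with $\langle\phi_x^2\rangle=0$. Define
\[
\Gamma(x,y)=-\varepsilon_x\varepsilon_y\big(\langle\phi_x\phi_y\rangle-u^2\big).
\]
We use an identity of Heilmann and Lieb \cite{HL}, in which the arguments denote deleted vertices. For $x\ne y$,
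\[
Z_z(x)Z_z(y)-Z_z(x,y)Z_z=\sum_\gamma(-1)^{|\gamma|}w(\gamma)Z_z(\gamma)^2 ,
\]
where $\gamma$ runs over self-avoiding paths from $x$ to $y$ and $|\gamma|$ counts edges. Thus $\Gamma$ has non-negative entries. There are as many uncovered even vertices as uncovered odd ones, which gives $\sum_y\Gamma(x,y)=u/z$. Summing over the possible states of one vertex gives
\begin{equation}\label{eq:sum}
1=zu+Wu^2+\tr(J\Gamma),
\end{equation}
where $\tr$ is the normalised trace. In particular $Wu^2\le1$ for every $z>0$, and $\|\Gamma\|\le d^5$.

Next we use Gaussian domination, as in \cite{SS}. For real $(t_x)$, take the labels $h_x=\exp(z\phi+iWt_x\phi-Wt_x^2/2)$ and $\psi_{x,\mathsf c}=\sqrt{w_{\mathsf c}}(\phi+it_x)$. Then
\[
\Xi=Z_z\,\big\langle e^{i(\phi,\varepsilon(W-J)t)}\big\rangle\,e^{-(t,(W-J)t)/2},
\]
which equals $Z_z$ for constant $t$. So $|\Xi|\le Z_z$ by Proposition~\ref{prop:chess}. To second order in $t$, this says that $(W-J)\Gamma(W-J)\le W-J$ as quadratic forms.

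Let $\Pi$ be the spectral projection of $J$ onto $[-\kappa W,\kappa W]$. It follows that
\[
B:=\frac1{W(1-\kappa)}-\Pi\Gamma\Pi\ \ge\ 0 .
\]
Under $\tr$, the spectrum of $J$ is distributed as a sum of $d+1$ independent, bounded, symmetric variables. Hence $\tr(J\Pi)=0$, and $\tr(1-\Pi)\le2e^{-c\sqrt d}$ by Hoeffding's inequality. All these matrices have constant diagonal, so the entries of $\Gamma-\Pi\Gamma\Pi$ are $O(d^{-10})$. Therefore
\[
\tr(J\Gamma)\le\kappa W\tr B+O(d^{-9}).
\]
Since $\Gamma(x,x)=u^2$, equation \eqref{eq:sum} gives $W\tr B\le C\kappa+\kappa W\tr B$. All entries of $B$ are thus $O(\kappa/W)$, and
\[
\langle\phi_x\phi_y\rangle=u^2+\Gamma(x,y)=\frac{1+O(\kappa)}W\qquad\text{for }x\sim y .
\]

The last quantity is twice the derivative of $p_z=|\mathcal V|^{-1}\log Z_z$ in the weight of the class of $\{x,y\}$. Also $0\le p_z-p_0\le z$, because $u\le1$. We integrate from the original weights $w$ to $w'=we^{2a_x}$, and obtain
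\[
p_0(w')-p_0(w)\le\frac12\log\frac{W'}W+\frac{C\kappa}W\sum_{\mathsf c}|w'_{\mathsf c}-w_{\mathsf c}|+d^{-5}.
\]
Proposition~\ref{prop:chess} with $h_x=1$ and $\psi_{x,\mathsf c}=\sqrt{w_{\mathsf c}}\,e^{a_x(\mathsf c)}\phi$ completes the proof.
\end{proof}

\section{Probabilistic estimates}\label{sect:prob}

Until Section~\ref{sect:KT} we look only at monomers and blue dimers. A dimer is \emph{horizontal} if it joins two fibres. For $v\in\Lambda$, let $A_v\subset H$ be the set of sites $x$ such that $(v,x)$ is a monomer or is covered by a horizontal dimer. These sites are \emph{deleted}, and the others are \emph{alive}. The remaining dimers of the fibre form a perfect matching $D_v$ of $H\setminus A_v$. For an edge $e$ of $\Lambda$, let $X_e$ be the set of \emph{even} sites $x\in H$ at which a horizontal dimer lies over $e$.

When working in one fibre we drop the index $v$, and use the following notation.
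\begin{itemize}
\item $Dx$ is the partner of $x$, $g(x)$ is the number of deleted neighbours of $x$, and $\deg x=\Delta-g(x)$.
\item $V(x)=g(x)-g(Dx)$ for alive even $x$, and $V(x)=0$ for deleted even $x$.
\item $N_j(y)$ is the number of alternating cycles through $y$ that contain $j$ dimers.
\item $P$ is the transition matrix of simple random walk on $H$. Norms use counting measure.
\item $q=\lfloor\sqrt d\rfloor$, $s_0=\lceil20\log d\rceil$ and $T=\lfloor d\log^2d\rfloor$.
\end{itemize}

\begin{defn}[Regular fibre]
A fibre is \emph{regular} if
\begin{enumerate}
\item[(R1)] $g\le\Delta/10$ everywhere, and $g\le\log d$ outside a set of at most $Nd^{-5}$ sites;
\item[(R2)] $\big||X_e|\Delta/N-1\big|\le d^{-1/5}$ for the four incident edges $e$;
\item[(R3)] $\|P^{2q}V\|_2\le d^{-1/16}\sqrt N$;
\item[(R4)] $\sum_y\sum_{j=2}^{s_0}(2/\Delta)^jN_j(y)\le d^{-3/2}N$.
\end{enumerate}
\end{defn}

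By (R1), $\|g\|_p\le CN^{1/p}\log d$ for $1\le p\le4$. In particular $|A|\le CN\log d/d$.

\begin{prop}\label{prop:reg}
The events that the fibre over $v$ is not regular form a $d^{-c}$-rare family.
\end{prop}
\begin{proof}
At the cost of a square root, we may restrict to vertices $v$ of one parity.

\emph{Condition (R1).} By Lemma~\ref{lem:crude}, any $j$ given sites in these fibres are all deleted with probability at most $(C/\Delta)^j$. Hence
\[
\E\prod_{v\in I}\#\{x:g_v(x)\ge j\}\le(2NC^j/j!)^{|I|}.
\]
Apply Markov's inequality with $j=\lceil\Delta/10\rceil$ and with $j=\lceil\log d\rceil$.

\emph{Condition (R4).} A closed walk of length $2j$ uses at most $j$ coordinates, so at most $(4j^2d)^j$ of them start at a given site. Lemma~\ref{lem:crude} bounds the expectation of the sum in (R4) by
\[
2N\sum_{j=2}^{s_0}(Cj^2/d)^j\le CNd^{-2}.
\]
This bound is multiplicative over fibres, and Markov's inequality applies again.

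\emph{Condition (R2).} Apply Lemma~\ref{lem:sharp} with $a=\pm cd^{-1/5}$ on the relevant class at the even sites. The failure probability is at most $\exp(-cNd^{-7/5})$. This bound and the two below are multiplicative over fibres, because the bound in Lemma~\ref{lem:sharp} is additive in $U$.

\emph{Condition (R3).} Let $\Phi$ be the set of functions $P^{2q}f$, where $f$ is defined on the even sites and $|f|\le1$. By Hoeffding's inequality, $P$ has at most $4Ne^{-cd}$ eigenvalues outside $[-\frac12,\frac12]$. Every element of $\Phi$ is within $4^{-q}\sqrt N$ of the span of the corresponding eigenvectors. So $\Phi$ contains a $(\sqrt N/d)$-net in $\ell^2$ with at most $\exp(Nd^{-3})$ elements.

Take $\varphi$ in the net and put $\psi=P\varphi$. Then
\[
\frac1\Delta\sum_{y\text{ odd}}\sum_{x\sim y}(\varphi(x)-\psi(y))^2=\|\varphi\|_2^2-\|P\varphi\|_2^2\le N/q .
\]
Apply Lemma~\ref{lem:sharp} with $a_y=\frac14(\varphi(x)-\psi(y))^2$ on the class of $\{x,y\}$. Outside an event of probability $e^{-N/q}$,
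\begin{equation}\label{eq:a}
\sum_{y\text{ odd, alive}}(\varphi(Dy)-\psi(y))^2\le CN/q .
\end{equation}
Now apply it on the horizontal classes and the rungs, with $a=\pm cd^{-1/5}\psi$ at odd sites and $a=\mp cd^{-1/5}P\psi$ at even sites. The linear terms cancel. Outside an event of probability $\exp(-cNd^{-7/5})$,
\begin{equation}\label{eq:b}
\Big|\sum_{x\text{ even}}\varphi g-\sum_{y\text{ odd}}\psi g\Big|=\Delta\Big|\sum_{y\in A\text{ odd}}\psi(y)-\sum_{x\in A\text{ even}}P\psi(x)\Big|\le Nd^{-1/5}.
\end{equation}
Both bounds survive a union bound over the net.

Assume that (R1) holds and that \eqref{eq:a} and \eqref{eq:b} hold on the net. We have $(V,\varphi)=\sum_x\varphi(x)g(x)-\sum_y\varphi(Dy)g(y)$, with sums over alive sites. By Cauchy--Schwarz, $|(V,\varphi)|\le CNd^{-1/5}$ on the net, and hence on $\Phi$. This means that $\|P^{2q}V\|_1\le CNd^{-1/5}$. Interpolation with $\|P^{2q}V\|_4\le CN^{1/4}\log d$ gives (R3).
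\end{proof}

\section{The flow representation}\label{sect:rep}

\subsection{The alternating walk}

Fix a set $A\subset H$ with $g\le\Delta/8$, and a perfect matching $D$ of $H\setminus A$.

\begin{lem}[Extension]\label{lem:ext}
Let $F$ be a function on the alive sites, and let $\mathcal E$ be the sum of $(F(x)-F(y))^2$ over the edges between alive sites. Extend $F$ to each deleted site by its average over the alive neighbours. Then the same sum over all edges of $H$ is at most $C\mathcal E$.
\end{lem}
\begin{proof}
Let $x$ be deleted. Call two alive neighbours $x+s$ and $x+t$, with $t\ne\pm s$, \emph{linked} if $x+s+t$ is alive. Each alive neighbour is linked to at least $0.7\Delta$ others, so any two have at least $0.4\Delta$ links in common. Therefore
\[
\sum_{y\sim x\text{ alive}}(F(y)-F(x))^2\le\frac C\Delta\sum_{y,y'\text{ linked}}(F(y)-F(y'))^2 .
\]
Route each linked pair through $x+s+t$ and sum over $x$. Each edge is used at most $C\Delta$ times, so the total is at most $C\mathcal E$.

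If $x\sim x'$ are both deleted, there are at least $0.7\Delta$ paths $x,x+s,x'+s,x'$ whose inner sites are alive. Average over these paths. Again each edge is used at most $C\Delta$ times.
\end{proof}

On the alive odd sites, define the matrix
\[
\Q(y,y')=\frac{\one\{Dy\sim y'\}}{\sqrt{\deg Dy\,\deg y'}} .
\]

\begin{lem}[Mixing]\label{lem:mix}
We have $\|\Q\|\le1$ and $\sum_{y,y'}\Q^T(y,y')^2\le1+1/d$. For $s\ge s_0$ we have $\Q^s(y,y')\le d^{-10}$. If the fibre is regular, then with $\delta=d^{-1/17}$ and for all $s\le T$,
\begin{equation}\label{eq:mix}
\|\Q^s1-1\|_2^2+\|\Q^{*s}1-1\|_2^2\le C\delta N,\qquad\sum_{y,y'}\Big(\Q^T(y,y')-\frac1N\Big)^2\le C\delta .
\end{equation}
\end{lem}
\begin{proof}
Given $f$, put $F=f/\sqrt{\deg}$ on the alive odd sites. On the alive even sites, and then on the deleted sites, define $F$ as its average over the alive neighbours. Then $\Q f(Dx)=\sqrt{\deg x}\,F(x)$. With $\mathcal E(f)$ the energy of $F$ from Lemma~\ref{lem:ext}, this gives
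\[
\|f\|_2^2-\|\Q f\|_2^2=\mathcal E(f)\ge0 .
\]
By that lemma, the restriction of $F$ to either parity class of $H$ satisfies
\begin{equation}\label{eq:dir}
\Delta\,(F,(1-P^2)F)\le C\mathcal E(f).
\end{equation}

On the odd class we have $\|f\|_2^2\le\Delta\|F\|_2^2$. By the min-max principle, the ordered eigenvalues of $1-\Q^*\Q$ are at least $c$ times those of $1-P^2$ on the odd sites. H\"older's inequality for Schatten norms then gives
\[
\sum_{y,y'}\Q^T(y,y')^2\le\operatorname{Tr}(\Q^*\Q)^T\le\sum_{\lambda\in\operatorname{spec}P}e^{-cT(1-\lambda)}\le(1+Ke^{-cT/d})^d\le1+\frac1d .
\]

For $f\ge0$ we have $\Q f(y)\le\frac87Pf(Dy)$. Splitting the spectrum of $P$ at $\pm\frac12$ gives $\|Pf\|_2\le\frac12\|f\|_2+Ce^{-cd}\|f\|_1$. By iteration,
\[
\|\Q^{s_0}\one_{\{y\}}\|_2\le(4/7)^{s_0}+C(8/7)^{s_0}e^{-cd}\le d^{-10}.
\]
The bound for $s\ge s_0$ follows because $\|\Q\|\le1$.

Now let the fibre be regular, and put $f_0=\sqrt{\deg}$. For any $f$,
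\[
(f_0,\Q f-f)=\sum_{x\text{ even, alive}}F(x)\big(\sqrt{\deg x\,\deg Dx}-\deg x\big)=\sum_xF(x)\Big(\frac{V(x)}2+O\Big(\frac{V(x)^2}\Delta\Big)\Big).
\]
Take $f=\Q^sf_0$, so that $\|F\|_2\le C\sqrt N$ on the even sites. By \eqref{eq:dir}, $\|(1-P^{2q})F\|_2^2\le Cq\mathcal E(f)/\Delta$. Using (R1) and (R3), we obtain
\[
|(f_0,\Q f-f)|\le CNd^{-1/16}+C\log d\,\sqrt{Nq\mathcal E(f)/\Delta}.
\]
Sum this over at most $T$ values of $s$, using $\sum_s\mathcal E(\Q^sf_0)\le\|f_0\|_2^2\le\Delta N$. The total is at most
\[
CN\big(Td^{-1/16}+\sqrt{qT}\log d\big)\le\delta\|f_0\|_2^2 .
\]
So the unit vector $\hat f=f_0/\|f_0\|_2$ satisfies $(\hat f,\Q^s\hat f)\ge1-\delta$ for $s\le T$.

Expanding squares shows that $\|\Q^s\hat f-\hat f\|_2^2$, $\|\Q^{*s}\hat f-\hat f\|_2^2$ and $\sum(\Q^T(y,y')-\hat f(y)\hat f(y'))^2$ are all $O(\delta)$. By (R1), $\hat f$ is within $C\log d/d$ of the constant $N^{-1/2}$ in $\ell^2$. This proves \eqref{eq:mix}.
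\end{proof}

\subsection{Moving a deleted site}

Let $a\in X_e\subset A$, and let $a'$ be an alive even site. Let $g_a$ and $\deg_a$ be defined with $A\setminus\{a\}$ in place of $A$. Consider the self-avoiding alternating paths
\[
\gamma=(a,y_0,Dy_0,y_1,\dots,y_\ell,Dy_\ell=a'),\qquad \ell\le T,\qquad g_a(y_0),\,g_a(y_\ell)\le\log d .
\]
Define
\[
\mathsf F(D,a,a')=N\sum_\gamma\binom T\ell\Delta^{\ell-T-1/2}\prod_{x\in\gamma\setminus\{a,a'\}}(\deg_ax)^{-1/2}.
\]
Set $\mathsf F=0$ if $a'$ is deleted, if $\max g_a>\Delta/10$, or if $|X_e|<N/(2\Delta)$. With this convention $\mathsf F$ is defined for every $A$.

Let $\mathcal Z(A)$ be the number of perfect matchings of $H\setminus A$, and let $\bar{\mathsf F}(A,a,a')$ be the average of $\mathsf F$ over them. Put $A'=(A\setminus\{a\})\cup\{a'\}$. Switching along $\gamma$ gives a perfect matching of $H\setminus A'$, for which the reversed path is admissible and has the same weight. Hence
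\begin{equation}\label{eq:switch}
\mathcal Z(A)\,\bar{\mathsf F}(A,a,a')=\mathcal Z(A')\,\bar{\mathsf F}(A',a',a).
\end{equation}

\begin{lem}\label{lem:F}
Let $a$ be uniform in $X_e$, and let $a'$ be an independent uniform even site. Then $\E_{a,a'}\mathsf F^2\le C\log d$. If the fibre is regular, then $\E_{a,a'}(\mathsf F-1)^2\le d^{-c}$.
\end{lem}
\begin{proof}
We may assume that $\mathsf F$ is not identically zero. Then $g\le\Delta/8$ and $|X_e|\ge N/(2\Delta)$. For alive $a'$ put
\[
\mathsf F^*=\frac N\Delta\sum_{y\sim a\text{ alive},\ g_a(y)\le\log d}\Q^T(y,Da'),
\]
and put $\mathsf F^*=0$ for deleted $a'$.

Expand $\Q^T$ as a sum over walks $y_0,\dots,y_T$, and call a step with $y_{s+1}=y_s$ a \emph{hold}. There are $\binom T\ell$ ways of inserting holds into $\gamma$. Since $\Q(y,y)\ge1/\Delta$ and $\deg_a\ge\deg$,
\begin{equation}\label{eq:upper}
0\le\mathsf F\le(1+C\log d/d)\,\mathsf F^* .
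\end{equation}
Each $y$ occurs in $\mathsf F^*$ for at most $1+\log d$ choices of $a$. So Cauchy--Schwarz and Lemma~\ref{lem:mix} give the first claim.

Let the fibre be regular. By (R1), the expected fraction of neighbours of $a$ that are omitted from $\mathsf F^*$ is $O(\log d/d)$, and so is the probability that $a'$ is deleted. The same argument, now with \eqref{eq:mix}, gives $\E(\mathsf F^*-1)^2\le C\delta\log d$. By \eqref{eq:upper}, it remains to show that $\E(\mathsf F^*-\mathsf F)_+\le d^{-c}$.

A collection of walks of total $\Q$-weight $m$ contributes at most $Cm\log d/N$ to $\E\mathsf F^*$. We discard the following weights.
\begin{enumerate}
\item[(i)] Walks with $g(y_T)>\log d$. Their weight is at most $Nd^{-5/2}$, by (R1) and $\|\Q\|\le1$.
\item[(ii)] Walks in which $y_s$ and $y_t$ are within graph distance $2$ for some $t\ge s+s_0$. Their weight is at most $CT^2\Delta^2d^{-10}N$, by Lemma~\ref{lem:mix}.
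\item[(iii)] Walks containing a segment of $k<s_0$ steps that becomes a simple cycle when its holds are removed.
\item[(iv)] The excess $r_1(y)=\Q(y,y)-1/\Delta$ in the weight of each hold.
\end{enumerate}
For $k\ge2$, let $r_k(y)$ be the weight of the segments in (iii) that start at $y$. We have $r_k\le C/\Delta$ for all $k\ge1$. For $k\ge2$ this holds because $\Q^k(y,y)\le\|\Q\one_{\{y\}}\|_2\|\Q^*\one_{\{y\}}\|_2$. Moreover $\sum_{k<s_0}\|r_k\|_1\le CNd^{-3/2}$, by (R4) and (R1). By \eqref{eq:mix}, the weight lost in (iii) and (iv) is at most
\[
\sum_{s,k}\big(\Q^{*s}1,\,r_k\,\Q^{T-s-k}1\big)\le CT\sum_{k<s_0}\big(\|r_k\|_1+\delta N\|r_k\|_\infty\big)\le CN\delta\log^3d .
\]

Each remaining walk defines an admissible path $\gamma$. By (ii), this path visits at most $s_0$ neighbours of $a$. So replacing $\deg$ by $\deg_a$ costs a factor $1-O(s_0/\Delta)$, and the claim follows.
\end{proof}

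\subsection{From dimers to flows}\label{sect:toflow}

For each edge $e$ of $\Lambda$, put $n_e=|X_e|$. Independently for each $e$, choose an ordering $\pi_e$ of the even sites of $H$, uniformly among those whose first $n_e$ elements form $X_e$. Let $\xi$ consist of the monomer set and the horizontal blue dimers at odd sites of $H$. We call $(\xi,\pi)$ the \emph{environment}.

Given the environment, the vector $n$ determines the deleted sets $A_v(n)$. Each of them must contain as many even as odd sites. This is a constraint $\sum_{e\ni v}n_e=\sigma_v$, where $\sigma_v$ depends only on $\xi$. It also fixes $\sum_en_e$. The conditional law of $n$ is therefore proportional to $\prod_vU_v$ on the vectors satisfying the constraints, where
\begin{equation}\label{eq:U}
U_v=\mathcal Z(A_v(n))\prod_{e\ni v}b(n_e)^{1/2},\qquad b(k)=\binom Nk\Delta^{-k}.
\end{equation}
Here $U_v=0$ if a site is deleted twice, or if some $n_e\notin[0,N]$.

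Distinguish an edge $e(v)$ at each $v$, and let $n(v)\in\Z^3$ list the values of $n$ on the other three edges. We regard $U_v$ as a function of $n(v)$, with the fourth value computed from the constraint. We call $v$ \emph{$(R,\epsilon)$-flat} if
\begin{equation}\label{eq:flat}
U_v(n')\ge(1-\epsilon)\,U_v(n(v))\qquad\text{for all }n'\in\Z^3\text{ with }|n'-n(v)|\le2R+2 .
\end{equation}

\begin{prop}\label{prop:flat}
Fix $R$ and $\epsilon>0$. If $d$ is large enough, the events that $v$ is not $(R,\epsilon)$-flat form an $\epsilon$-rare family.
\end{prop}
\begin{proof}
In this proof, constants may depend on $R$ and $\epsilon$. Let $I\subset\Lambda$ have mutual graph distances at least $3$. Condition on $\xi$, and on $X_e$ for all edges $e$ that do not meet $I$. For $v\in I$, consider the sets $X=(X_e)_{e\ni v}$, their orderings, and the matchings in the fibres over $v$ and its four neighbours. These data are conditionally independent for different $v$. Let $p_v$ be the conditional probability that one of these five fibres is not regular.

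\emph{One relocation.} Fix $e=\{v,v'\}$. Let $\nu$ be the conditional law of $(X,a,a')$, with $a,a'$ as in Lemma~\ref{lem:F}. The \emph{relocation} $\iota$ replaces $a$ by $a'$ in $X_e$ and exchanges the names $a$ and $a'$. It does nothing if $a'\in X_e$ or $X_e=\emptyset$. It is an involution.

By Lemma~\ref{lem:F} and Jensen's inequality, for $u\in\{v,v'\}$,
\[
\nu\big((\bar{\mathsf F}_u-1)^2\big)\le\beta:=d^{-c}+Cp_v\log d .
\]
We may assume $\beta\le1$. The only factors of $\nu$ that $\iota$ changes are $\mathcal Z(A_v)$ and $\mathcal Z(A_{v'})$. By \eqref{eq:switch}, the measure $\bar{\mathsf F}_v\bar{\mathsf F}_{v'}\nu$ is therefore $\iota$-invariant. It is within $3\sqrt\beta$ of $\nu$ in $\ell^1$, so
\[
\|\nu-\nu\circ\iota\|_1\le6\sqrt\beta .
\]
Hence both $\bar{\mathsf F}_v$ and $\bar{\mathsf F}_v\circ\iota$ are close to one with high $\nu$-probability. Using \eqref{eq:switch} again, a relocation multiplies $\mathcal Z(A_v)$ by at least $1-\epsilon'$, except with probability $C\sqrt\beta/\epsilon'$. It also changes the law of $X$ by at most $6\sqrt\beta$, so this estimate can be iterated.

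\emph{Flatness.} Fix a difference $n'-n(v)$ as in \eqref{eq:flat}. The set $A_v(n')$ is obtained from $A_v$ in two steps. One removes $j\le6R+6$ uniformly chosen elements from prescribed sets $X_e$. One then adds $j$ sites, chosen uniformly outside prescribed sets $X_e$. On (R2), this can be coupled with $j$ successive relocations, up to an error $O(1/d)$. Also on (R2), the factors $b$ in \eqref{eq:U} change by $1+O(d^{-1/5})$.

A union bound over $n'$ shows that $v$ fails to be flat with conditional probability at most $C\sqrt\beta$. For any fixed $\epsilon_1>0$ and large $d$, this is at most $2\epsilon_1+C\epsilon_1^{-1}p_v\log d$.

By conditional independence and Proposition~\ref{prop:reg}, $\E\prod_{v\in I'}p_v\le(5d^{-c})^{|I'|}$ for all $I'\subset I$. So all vertices of $I$ fail with probability at most $(3\epsilon_1)^{|I|}$. Every subset of $\Lambda$ contains such a set $I$ with at least $1/13$ of its points. Take $3\epsilon_1=\epsilon^{13}$.
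\end{proof}

\section{A multiscale theorem for integer flows}\label{sect:flows}

In this section all constants are absolute. Orient each edge of $\Lambda$ from its even to its odd endpoint, and regard integer functions $n$ on the edges as flows. Thus $\dv n(v)=\pm\sum_{e\ni v}n_e$, with sign $+$ at even $v$. The edges $e(v)$ and the notation $n(v)$ are as in Section~\ref{sect:toflow}.

We consider an arbitrary random environment, consisting of finitely supported functions $U_v:\Z^3\to[0,\infty)$ and a function $\mathsf s:\Lambda\to\Z$. Given the environment, $n$ has law
\[
\frac1{Z_0}\one\{\dv n=\mathsf s\}\prod_vU_v(n(v)).
\]
Fix even vertices $v_1,v_2$ with $|v_1-v_2|\ge4$. Let $Z_\pm(i_1,i_2)$ be the sum of $\prod_vU_v(n(v))$ over the flows with
\[
\dv n=\mathsf s\pm(\one_{\{v_1\}}-\one_{\{v_2\}}),\qquad n_{e(v_1)}=i_1,\qquad n_{e(v_2)}=i_2 .
\]

\begin{thm}\label{thm:flow}
There are $\epsilon>0$ and $R_0,C<\infty$ such that the following holds for $R\ge R_0$. If the failures of \eqref{eq:flat} form an $\epsilon$-rare family, then
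\[
\E\sum_{i_1,i_2}\frac{\sqrt{Z_+(i_1+1,i_2)\,Z_-(i_1,i_2+1)}}{Z_0}\ \ge\ \frac14\,|v_1-v_2|^{-C/R^2}.
\]
\end{thm}

\subsection{Real heights and factors}

For a function $\varphi$ on the faces of $\Lambda$, let $\nabla\varphi(e)$ be its value on the left of $e$ minus its value on the right. Choose a representative $k$ in each class of integer flows modulo gradients of integer functions. A sum over flows $n$ is then a sum over $k$ and an integral over real heights $\varphi$ modulo integer constants, through
\[
n=k+\nabla\lfloor\varphi\rfloor .
\]
The real flow $j=k+\nabla\varphi$ satisfies $|j-n|<1$.

A \emph{factor} is a non-negative function $F(k,\varphi)$, defined for all integer flows $k$, together with a square of faces called its \emph{support}. It depends only on $\varphi$ on the support and on $k$ on the edges between faces of the support. We require that
\begin{equation}\label{eq:gauge}
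F(k+\nabla m,\varphi-m)=F(k,\varphi)\qquad\text{for all integer functions }m .
\end{equation}
In particular $F$ is invariant under adding integer constants to $\varphi$. It is \emph{neutral} if it is invariant under adding real constants.

Suppose that $F$ is neutral, that $\chi$ is an integer flow, and that $\chi+\nabla\theta=0$ within the support. Then on the support $\theta$ is a constant plus an integer function, and so
\begin{equation}\label{eq:neutral}
F(k\pm\chi,\varphi\pm\theta)=F(k,\varphi).
\end{equation}

We shall repeatedly write factors as sums or integrals of factors, and integrate out some of the heights. The indices of the chosen summands are called \emph{marks}. The heights not yet integrated out are \emph{live}. Two properties hold throughout.
\begin{enumerate}
\item[(a)] The decompositions hold for every $k$, whatever its divergence, and for almost every $\varphi$.
\item[(b)] The marks are realised as random variables. Given the environment and the marks, the law of $k$ and the live heights is proportional to the product of the current factors.
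\end{enumerate}

\paragraph{The first marks.}
Let $\omega$ be the probability density on $\R^3$ proportional to $\prod_i(1-t_i^2/R^2)_+^4$. For $a\in\R^3$, let $c_v(a)$ be the minimum of $U_v$ over the points within distance $R+1$ of $a$. Then
\[
U_v(n(v))=\int c_v(a)\,\omega(j(v)-a)\,da+U'_v,\qquad U'_v\ge0 .
\]
The factors $c_v(a)\omega(j(v)-a)$ are called \emph{smooth}, and $U'_v$ is called a \emph{pin}. Their support consists of the four faces around $v$.

To realise the marks, take independent vectors $\tau_v$ with density $\omega$, and independent uniform variables $\zeta_v\in[0,1]$. Put $a_v=j(v)-\tau_v$. Choose the smooth factor with mark $a_v$ if $\zeta_v\le c_v(a_v)/U_v(n(v))$, and choose the pin otherwise.

If $v$ receives a pin, then $v$ is not flat or $\zeta_v>1-\epsilon$. So the set $\mathcal P_0$ of pinned vertices is contained in a $2\epsilon$-rare set that is independent of $(\tau_v)$.

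The variables $Y_v=48(R-|\tau_v|)^{-2}$ are independent, with $\E Y_v\le C/R^2$ and $\E Y_v^2\le C/R^4$. For $t\in\R^3$ with $Y_v|t|^2\le1$, Taylor's formula gives
\begin{equation}\label{eq:taylor}
\log\frac{\omega(\tau_v+t)}{\omega(\tau_v)}\ge t\cdot\nabla\log\omega(\tau_v)-Y_v|t|^2 .
\end{equation}

\subsection{Removing a pin}

Let $B(p,r)$ be the set of faces whose centres are within distance $r$ of the vertex $p$. Besides smooth factors and pins, there will be neutral factors called \emph{holes}. A \emph{trial} at $(p,r)$ requires the following conditions.
\begin{enumerate}
\item[(T1)] Every pin meeting $B(p,3r)$ is supported in $B(p,r)$. Every other factor meeting $B(p,3r)$ is supported in $B(p,4r)$.
\item[(T2)] There is a function $\beta$ on the faces, determined by the marks, with $|\nabla\beta|\le C/r$. It vanishes on $B(p,\frac54r)$, equals one outside $B(p,\frac{11}4r)$, and is constant on the support of each hole.
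\end{enumerate}
In the trial we multiply all factors meeting $B(p,3r)$, and integrate out the live heights in $B(p,3r)$. This gives a factor $F$ with support $B(p,4r)$. We split it as
\[
F=F^0+F^1,\qquad F^0(k,\varphi)=\operatorname*{ess\,inf}_{t\in\R}F(k,\varphi+t),\qquad F^1=(F-F^0)_+ .
\]
The factor $F^0$ is a hole, and $F^1$ is a pin. The trial \emph{fails} if the mark selects $F^1$.

\begin{lem}\label{lem:trial}
The mark can be realised so that (b) holds and the following bound is satisfied. Conditionally on all variables sampled so far, the trial fails with probability at most
\[
\frac C{r^2}\sum_{r<|v-p|<3r}Y_v .
\]
\end{lem}
\begin{proof}
Let $\E'$ denote expectation given the environment, the marks, $k$, and the live heights outside $B(p,3r)$. In the integral defining $F(k,\varphi+t)$, translate the integration variables by $t\beta$. Pins and holes do not change, by (T1) and (T2). Hence
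\[
\frac{F(k,\varphi+t)}{F(k,\varphi)}\ge\E'\prod_v\frac{\omega(\tau_v+t\nabla\beta(v))}{\omega(\tau_v)},
\]
where $v$ runs over the smooth factors involved.

Over the same $v$, put $X=\min\{1,\sum_vY_v|\nabla\beta(v)|^2\}$ and
\[
S=\one\{X<1\}\sum_v\nabla\beta(v)\cdot\nabla\log\omega(\tau_v).
\]
By \eqref{eq:taylor}, the product is at least $1+tS-X$ for $|t|\le1$.

The left-hand side has period one in $t$. We may therefore take $t$ in $[0,1]$ or in $[-1,0]$, whichever makes $t\,\E'S\ge0$. It follows that $F^1/F\le\E'X$.

Now let the trial fail with conditional probability $X\cdot(F^1/F)/\E'X\le X$, with the convention $0/0=0$. Its $\E'$-average is $F^1/F$, as (b) requires.
\end{proof}

\subsection{Removing all pins}

Let $\ell_0$ be a large absolute constant, and put $\ell_{i+1}=\ell_i^{3/2}$. Let $J$ be the first index with $10\ell_{J+1}>L$. We perform stages $i=0,\dots,J-1$. At the start of stage $i$ there is a set $\mathcal P_i$ of \emph{seeds}, and every pin is supported in $B(p,\ell_i)$ for some seed $p$.

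\paragraph{Stage $i$.}
A seed is \emph{isolated} if no seed lies at a distance in $(10\ell_i,4\ell_{i+1}]$ from it. By a fixed rule, choose a maximal set of isolated seeds with mutual distances greater than $10\ell_i$. We call them \emph{centres}. Their mutual distances in fact exceed $4\ell_{i+1}$.

Let $m_i$ be the largest integer with $20\cdot4^{m_i}\ell_i\le\ell_i^{5/4}$. At each centre $p$, perform trials with radii $r=20\cdot4^m\ell_i$ for $0\le m<m_i$, and stop at the first success. The outcome is a hole or a pin supported in $B(p,\ell_i^{5/4})$.

To obtain $\mathcal P_{i+1}$, remove all seeds within distance $10\ell_i$ of a centre. Then restore the centres at which every trial failed.

\paragraph{The trials are permitted.}
Holes of earlier stages have diameter at most $\ell_i$, and the factors created at other centres are far away. So (T1) holds.

For (T2), we define a map $\psi_i$ of the continuous torus. It is the identity outside the Euclidean discs of radius $\ell_{i+1}$ around the centres of stage $i$. On each disc it is radial: it collapses the concentric disc of radius $2\ell_i^{5/4}$ to the centre, and it is affine in the radius on the remaining annulus. It moves points by at most $2\ell_i^{5/4}$, and its Lipschitz constant is at most $(1-2\ell_i^{-1/4})^{-1}$.

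Hence $\Psi_i=\psi_{i-1}\circ\dots\circ\psi_0$ is $2$-Lipschitz and moves points by at most $\ell_i/10$. By induction, it is constant on every hole of a stage before $i$. For $\beta(f)$ we take a piecewise linear function of $|\Psi_i(f)-p|/r$ that equals $0$ below $\frac32$ and $1$ above $\frac52$. This gives (T2).

\begin{lem}\label{lem:seeds}
If $2\epsilon\le\ell_0^{-8}$ and $R$ is large, then $\P(p\in\mathcal P_i)\le\ell_i^{-8}$ for all $p$ and all $i\le J$.
\end{lem}
\begin{proof}
If $p\in\mathcal P_{i+1}$, then $p\in\mathcal P_i$ and one of two things happens. Either some $p'\in\mathcal P_i$ satisfies $10\ell_i<|p-p'|\le4\ell_{i+1}$, or all $m_i$ trials at $p$ failed. Iterating this alternative produces a \emph{witness} for $p\in\mathcal P_i$. A witness is a collection of points of $\mathcal P_0$ and of failed trials.

By induction, the points of a witness and the annuli of its trials lie within distance $5\ell_i$ of $p$. It follows, again by induction, that the points are distinct and the annuli are disjoint.

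Apply Lemma~\ref{lem:trial} to the trials in reverse order, and then use the independence of the $Y_v$. A given witness with $x$ points and $y$ trials occurs with probability at most $(2\epsilon)^x(C/R^2)^y$. The sum $q_i$ of these bounds over all witnesses satisfies $q_0=2\epsilon$ and
\[
q_{i+1}\le81\ell_{i+1}^2q_i^2+(C/R^2)^{m_i}q_i .
\]
We have $4^{m_i}\ge\ell_i^{1/5}$. If $C/R^2\le4^{-25}$ and $q_i\le\ell_i^{-8}$, then $q_{i+1}\le82\ell_i^{-13}\le\ell_{i+1}^{-8}$.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:flow}}

Call the marks \emph{good} if $\mathcal P_J=\emptyset$ and if, for each $i<J$, no point of $\mathcal P_i$ is within distance $2\ell_{i+1}$ of $v_1$ or $v_2$. By Lemma~\ref{lem:seeds} and $L<10\ell_{J+1}$, this fails with probability at most
\[
C\sum_i\ell_{i+1}^2\ell_i^{-8}\le\frac14 .
\]
For good marks no pin remains. The faces around $v_1$ and $v_2$ are live and belong to no hole, and $\Psi_J$ is the identity on them. Each $\psi_i$ changes the distance from a point to $\{v_1,v_2\}$ by a factor $1+O(\ell_i^{-1/4})$. So $\Psi_J$ changes it by at most a factor two.

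\paragraph{The shift.}
Put $r=|v_1-v_2|$. Take a rhombus whose long diagonal is a shortest segment from $v_1$ to $v_2$, and whose other diagonal is ten times shorter. Let $\Theta$ increase affinely from $0$ to $1$ along each section of the rhombus perpendicular to the long diagonal, and let $\Theta$ vanish outside. As a map to $\R/\Z$, it is continuous away from $v_1,v_2$. Its gradient is at most $C$ divided by the distance to $\{v_1,v_2\}$.

Let $\vartheta(e)$ be the increment of $\Theta\circ\Psi_J$ along the edge dual to $e$. For the appropriate orientation of $\Theta$, we have $\dv\vartheta=\one_{\{v_1\}}-\one_{\{v_2\}}$. Moreover $\vartheta$ vanishes within every hole. If $\theta$ is a real lift of $\Theta\circ\Psi_J$ at the centres of the faces, then $\chi=\vartheta-\nabla\theta$ is an integer flow.

Keeping $\chi$ fixed, change $\theta$ by bounded amounts on the faces adjacent to $e(v_1)$ and $e(v_2)$. We do this so that $\theta$ is an integer on the right of each of these edges, and so that $\vartheta=\chi+\nabla\theta$ satisfies
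\begin{equation}\label{eq:half}
\vartheta(e(v_1))=\tfrac12,\qquad\vartheta(e(v_2))=-\tfrac12 .
\end{equation}
Then $|\vartheta(v)|\le t_v$ for a deterministic family $(t_v)$. If $v$ is at distance $h$ from $\{v_1,v_2\}$, we may take $t_v=C/(1+h)$ for $h\le Cr$, and $t_v=0$ otherwise. Thus $\sum_vt_v^2\le C\log r$ and $\sum_vt_v^4\le C$.

\paragraph{Its cost.}
For fixed good marks, the maps $(k,\varphi)\mapsto(k\pm\chi,\varphi\pm\theta)$ preserve Lebesgue measure. They send the configurations counted by $Z_0$ to configurations with the divergence required in $Z_\pm$. By \eqref{eq:neutral}, the holes are unchanged. So the weight is multiplied by
\[
\varrho_\pm=\prod_v\frac{\omega(\tau_v\pm\vartheta(v))}{\omega(\tau_v)},
\]
where the product is over the remaining smooth factors.

By \eqref{eq:half}, the resulting integer flows $n^\pm$ satisfy $n^+-n^-=1$ on $e(v_1)$ and $n^+-n^-=-1$ on $e(v_2)$. Let $G_{i_1,i_2}$ be the event that the marks are good, that $n^-_{e(v_1)}=i_1$, and that $n^+_{e(v_2)}=i_2$. Write $\E_U$ for expectation given the environment. Using (a) and (b), and dropping all other marks,
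\[
\frac{Z_+(i_1+1,i_2)}{Z_0}\ge\E_U\big[\varrho_+;G_{i_1,i_2}\big],\qquad\frac{Z_-(i_1,i_2+1)}{Z_0}\ge\E_U\big[\varrho_-;G_{i_1,i_2}\big].
\]
By Cauchy--Schwarz, the quantity in the theorem is at least $\E[\sqrt{\varrho_+\varrho_-}\,;\text{ good marks}]$.

Suppose that $Y_vt_v^2\le1$ for all $v$. Then the linear terms in \eqref{eq:taylor} cancel, and
\[
\sqrt{\varrho_+\varrho_-}\ge\exp\Big(-\sum_vY_vt_v^2\Big).
\]
The supposition fails with probability at most $\sum_vt_v^4\,\E Y_v^2\le C/R^4\le\frac14$. By Markov's inequality, $\sum_vY_vt_v^2\le CR^{-2}\log r$ outside an event of probability $\frac14$. With probability at least $\frac14$, both conditions hold and the marks are good. This proves the theorem.\qed

\section{The Kosterlitz--Thouless phase}\label{sect:KT}

\begin{proof}[Proof of Theorems~\ref{thm:dimer} and~\ref{thm:mdd}]
Take $\epsilon$, $R_0$ and $C$ from Theorem~\ref{thm:flow}, and choose $R\ge R_0$ with $C/R^2\le\eta/2$. Let $d$ be so large that Proposition~\ref{prop:flat} applies. From now on constants may depend on $d$, but not on $L$, $v$ or $\rho\le\rho_0$.

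Let $v_i'$ denote the odd endpoint of $e(v_i)$. Given an odd $v$ with $|v|\ge5$, choose even vertices $v_1,v_2$ with $v_2-v_1'=v$. For even sites $x_1,x_2\in H$, put $b_i=(v_i,x_i)$ and $w_i=(v'_i,x_i)$. Define
\[
\mathcal C_M(x,y)=\one\{x,y\notin M\}\,\frac{|\mathcal D(M\cup\{x,y\})|}{|\mathcal D(M)|},
\]
so that $\G_\rho=\E_\rho\,\mathcal C_M$.

\emph{From flows to monomers.} Given the environment, let $x_1$ be element number $i_1+1$ of $\pi_{e(v_1)}$, and let $x_2$ be element number $i_2+1$ of $\pi_{e(v_2)}$. We index the terms in Theorem~\ref{thm:flow} by $(x_1,x_2)$.

In $Z_+(i_1+1,i_2)$, the fibre over $v_1'$ loses the first $i_1+1$ sites of $\pi_{e(v_1)}$. The fibre over $v_1$ loses only the first $i_1$, because $U_{v_1}$ computes its fourth value from the constraint. Similarly, the fibre over $v_2$ loses one more site of $\pi_{e(v_2)}$ than the fibre over $v_2'$. Thus $Z_+(i_1+1,i_2)$ counts blue matchings that miss $w_1$ and $b_2$. In the same way, $Z_-(i_1,i_2+1)$ counts blue matchings that miss $b_1$ and $w_2$.

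Given $M$, the law of the environment is proportional to $Z_0$. After summing over orderings, every blue matching counted by $Z_0$ has the same weight. Every matching counted by $Z_\pm$ has at most $C$ times that weight, since the factors differ only at $e(v_1)$ and $e(v_2)$ and by a bounded power of $\Delta$. Hence, for fixed $x_1,x_2$,
\[
\E[Z_+/Z_0\mid M]\le C\,\mathcal C_M(w_1,b_2),\qquad\E[Z_-/Z_0\mid M]\le C\,\mathcal C_M(b_1,w_2).
\]
By Theorem~\ref{thm:flow} and Cauchy--Schwarz, one of the $N^2$ pairs $(x_1,x_2)$ satisfies
\begin{equation}\label{eq:final}
\E_\rho\sqrt{\mathcal C_M(w_1,b_2)\,\mathcal C_M(b_1,w_2)}\ge c|v|^{-\eta/2}.
\end{equation}

\emph{The two-point function.} By \eqref{eq:final} and Cauchy--Schwarz, $\G_\rho(w_1,b_2)\,\G_\rho(b_1,w_2)\ge c|v|^{-\eta}$. Since $\G_\rho\le1$, the first bound in \eqref{eq:main} holds with $x=b_2-w_1$.

\emph{Loops.} Superimpose a blue matching that misses $M\cup\{w_1,b_2\}$ and a red matching that misses $M\cup\{b_1,w_2\}$. We obtain loops and two paths. By parity, no path joins $b_1$ to $w_1$. So both paths go from $\{b_1,w_1\}$ to $\{b_2,w_2\}$.

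Exchange the colours along the path that starts at $b_1$. Then $b_1$ and $w_1$ lack the same colour, and so do $b_2$ and $w_2$. Adding these two dimers closes a single loop through all four vertices. This map is injective and preserves $M$. By \eqref{eq:final},
\[
\P_\rho(w_1\leftrightarrow b_2)\ge\E_\rho\big[\mathcal C_M(w_1,b_2)\,\mathcal C_M(b_1,w_2)\big]\ge c|v|^{-\eta}.
\]
This completes the proof of \eqref{eq:main}.

\emph{The remaining bounds.} Summing \eqref{eq:main} over $v$ gives the last two bounds in \eqref{eq:cor}. For the first, take $v=(t,0)$ and the corresponding $x$. Consider the reflection in the first coordinate that exchanges $0$ and $t$. The Cauchy--Schwarz inequality in the proof of Proposition~\ref{prop:chess}, together with translation invariance, gives $\G_\rho(o,x)\le\G_\rho(o,te_1)$.

Theorem~\ref{thm:dimer} is the case $\rho=0$.
\end{proof}

\end{document}
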